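\documentclass[11pt,letterpaper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[margin=1.08in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\textbf{Remark}}
\newtheorem*{question}{\textbf{Question}}

\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Lip}{\operatorname{Lip}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

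\title[Failure of the inviscid limit for SQG]
{Instantaneous failure of the inviscid limit\\ for the surface quasi-geostrophic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that vanishing viscosity fails to select a solution of the surface quasi-geostrophic equation in every supercritical Sobolev space. Given $1<s<2$, $T>0$ and $\eps>0$, there is a compactly supported datum $\theta_0$, smooth away from one point and with $\|\theta_0\|_{H^s(\R^2)}\le\eps$, that has the following property. If $\theta^\nu$ is the unique solution of the unforced viscous equation with this fixed datum, then
\[
\theta^\nu(t)\ \text{has a continuum of weak limit points as }\nu\to0,
\qquad\text{for every }t\in(0,T].
\]
The range of $s$ is optimal up to the endpoint $s=2$.
\end{abstract}

\maketitle

\noindent{\bf MSC(2020):} 35Q35, 35R25, 76E30

\noindent{\bf Keywords:} Surface quasi-geostrophic equation, Inviscid limit, Lack of selection, Ill-posedness

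\section{Introduction}

\subsection{Background}

This paper concerns the surface quasi-geostrophic (SQG) equation on $\R^2$ with viscosity $\nu\ge0$,
\begin{equation}\label{eq:SQG}
\begin{cases}
\partial_t\theta+u[\theta]\cdot\nabla\theta=\nu\Delta\theta,\\
u[\theta]=\nabla^\perp\Lambda^{-1}\theta,\\
\theta(\cdot,0)=\theta_0,
\end{cases}
\end{equation}
where $\Lambda=(-\Delta)^{1/2}$ and $\nabla^\perp=(-\partial_2,\partial_1)$. For $\nu>0$, a datum in $L^2\cap L^\infty$ has a unique global solution $\theta^\nu$, which is smooth at positive times \cite{CW}. By the compactness argument of Resnick \cite{Res}, any sequence of viscosities tending to zero has a subsequence along which $\theta^\nu$ converges in $C([0,T];L^2_{\rm weak})$ to a weak solution of the inviscid equation. These limits are called \emph{vanishing viscosity solutions}. They are the natural candidates for the physical solutions of the inviscid problem; see \cite{DY} for recent work on their properties. What is known about the inviscid problem depends on the position of the datum relative to the critical space $H^2$.

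\medskip
\textbf{Subcritical regime.}
For $s>2$ the inviscid equation is locally well-posed in $H^s$ \cite{CMT}. As long as its solution stays Lipschitz, an $L^2$ estimate shows that the whole family $\theta^\nu$ converges to it; see \cite{Wu}.

\medskip
\textbf{Critical regime.}
In $H^2$ the inviscid equation is strongly ill-posed, by the work of C\'ordoba and Mart\'inez-Zoroa \cite{CMZ} and of Jeong and Kim \cite{JK}.

\medskip
\textbf{Supercritical regime.}
C\'ordoba, Mart\'inez-Zoroa and O\.za\'nski found instantaneous loss of Sobolev regularity, across a gap for the two-dimensional Euler equation \cite{CMO1} and at a continuous rate for SQG with $\frac32<s<2$ \cite{CMO2}. Chen, Miao and Xie \cite{CMX} then obtained a gap loss for SQG in the whole range $1<s<2$. In these examples the solution is unique in a class of classical solutions, so it loses derivatives but remains determined by its datum.

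Non-uniqueness has been obtained in two ways. Convex integration yields very rough weak solutions \cite{BSV,BJN}. Following Vishik \cite{Vis}, Castro, Faraco, Mengual and Solera \cite{CFMS} used an unstable vortex to reach supercritical Sobolev spaces, with a singular external force; see also \cite{MS}. Non-uniqueness by itself does not decide whether $\theta^\nu$ converges, since viscosity can pick one solution out of many \cite{BTW}. Failure of selection is known for passive scalars in a prescribed rough velocity field \cite{CCS,HT}, and the selection problem for Vishik's forced Euler flows is studied in \cite{ACM}. On the physical side, Lorenz \cite{Lor} predicted that errors at arbitrarily small scales can reach the large scales in a bounded time, and simulations of SQG point in this direction \cite{VTB}. The following question is left open by these works.

\begin{question}
Fix a datum in a supercritical Sobolev space and apply no force. Must the viscous solutions $\theta^\nu$ converge as $\nu\to0$, at least for a short time?
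\end{question}

We answer it in the negative for every $s<2$.

\subsection{Main results}

Our first theorem is a rigorous form of Lorenz's prediction. A radial datum $\bar\theta_0$ is a steady state of the inviscid equation, and its viscous solutions $e^{\nu t\Delta}\bar\theta_0$ converge to it. Perturbations that vanish in the limit can destroy this convergence at once.

\begin{theorem}\label{thm:butterfly}
Let $1<s<2$, $T>0$ and $\eps>0$. There are a radial, compactly supported $\bar\theta_0$ with $\Norm{\bar\theta_0}_{H^s}\le\eps$, viscosities $\nu_n\to0$, and functions $P_n\in C_c^\infty(\R^2)$ with $\Norm{P_n}_{H^s}\to0$, such that the solutions $\theta^n$ of \eqref{eq:SQG} with viscosity $\nu_n$ and datum $\bar\theta_0+P_n$ satisfy
\[
\liminf_{n\to\infty}\Norm{\theta^n(t)-\bar\theta_0}_{H^{-m}}>0
\qquad\text{for every }t\in(0,T]\text{ and every }m\ge0 .
\]
\end{theorem}

In the main theorem nothing varies except the viscosity.

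\begin{theorem}[Instantaneous failure of the inviscid limit]\label{thm:main}
Let $1<s<2$, $T>0$ and $\eps>0$. There is a compactly supported $\theta_0\in C^\infty(\R^2\setminus\{0\})$ with
\[
\Norm{\theta_0}_{H^s}+\Norm{\theta_0}_{C^{0,s-1}}\le\eps
\]
whose viscous solutions $\theta^\nu$ behave as follows. For every $t\in(0,T]$ there are $g\in C_c^\infty(\R^2;\mathbb C)$ and $c>0$ such that, for every $\omega\in\R$, the numbers $\int\theta^\nu(t)\,g\dd x$ have a limit point as $\nu\to0$ on the ray $\{re^{i\omega}:r\ge c\}$.

In particular, $\theta^\nu(t)$ does not converge in the sense of distributions at any $t\in(0,T]$. The datum $\theta_0$ has a continuum of vanishing viscosity solutions, and they differ on every interval $(0,t]$.
\end{theorem}

\begin{remark}
The statement is false for $s>2$. We do not treat $s=2$. The datum is specially constructed, and we make no claim about generic data. We also make no claim about the Sobolev regularity of the limits at positive times. They belong to $L^\infty_t(L^1\cap L^\infty)$, as all vanishing viscosity solutions with such data do.
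\end{remark}

\begin{remark}
The starting point of this work is the mechanism of \cite{CMX}, in which an outer radial shell acts on an inner annulus across an empty gap. We use that nonlocal action in the outward direction and repeat it at infinitely many scales. Constructions in which each scale triggers the next are due to C\'ordoba and Mart\'inez-Zoroa, for instance in \cite{CMZipm}, where the cascade runs towards small scales. The use of an unstable vortex as a source of non-uniqueness comes from \cite{Vis,CFMS}. Instability through a resonance of edge waves is classical \cite{Fli}, and so is the passage from linear to nonlinear instability by a weak norm and a bootstrap \cite{BGS,Lin}. All the facts about the vortex that we need are proved in Appendix~\ref{app}.
\end{remark}

\subsection{Ideas of the proof}

Two observations drive the construction.

\begin{enumerate}[label=\textup{(\roman*)}]
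\item A small unstable vortex at the centre of a larger one excites it through its quadrupole field. Once the small vortex leaves the linear regime we know almost nothing about it, and its later field might cancel the earlier one. However, if the two unstable eigenvalues differ by a factor $1+\eta$, the linear stage is nearly resonant and contributes $\eta^{-1}$ times more than everything that follows. Hence the nonlinear stage never has to be described.

\item Viscosity acts as a switch. It damps all vortices below a certain size, and the smallest surviving vortex starts the chain. Different viscosities therefore respond to different parts of the same datum.
\end{enumerate}

\noindent{\bf Step 1. The radial background.}
We construct a vortex $\Theta$ with one dominant unstable mode $\phi$ and eigenvalue $z$, and set
\[
\bar\theta_0(x)=\sum_{k\ge0}(q\rho)^k\,\Theta(x/\rho^k),\qquad q=1+\eta,\qquad \rho\ll\eta\ll1 .
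\]
The $k$th term, called level $k$, has size $\rho^k$ and eigenvalue $q^kz$.

\smallskip
\noindent{\bf Step 2. Transmission.}
When the mode of level $k+1$ reaches a fixed small amplitude, it leaves a relative amplitude of order $\rho^5/\eta$ in the mode of level $k$. That mode then needs a time of order $q^{-k}\log(1/\rho)$ to reach the same fixed amplitude. These times are summable. All estimates in this step are in $L^2$, with or without weights.

\smallskip
\noindent{\bf Step 3. Control of the phase.}
For the viscosity $\nu_n=\rho(q\rho^2)^n$, level $n$ is almost inviscid and all deeper levels are damped. We seed level $n$ with $\Re(e^{i\vartheta}\phi)$. Errors in the phase accumulate along the chain, but its winding number in $\vartheta$ is preserved. So any phase at any outer level is attained for some $\vartheta$.

\smallskip
\noindent{\bf Step 4. Gluing.}
We put seeds at a sparse sequence of levels $n_j$. At viscosity $\nu_{n_j}$ the deeper seeds are negligible, and the outer seeds are overtaken by the signal coming from level $n_j$. Each seed can thus prescribe the outcome for its own viscosity.

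\subsection{Notation}

We use polar coordinates $(r,\varphi)$, write $B_R$ for the disc of radius $R$ about the origin, and denote by $u_r[h]$ the radial component of $u[h]$. A function has \emph{mode $m$} if it is of the form $f(r)e^{im\varphi}$. The pairing $\ip fg=\int fg\dd x$ is bilinear, and $\Norm{\cdot}_p$ is the $L^p(\R^2)$ norm. We also set
\[
\Lip(h):=\Norm{\nabla h}_\infty+\Norm{\nabla u[h]}_\infty,\qquad
\Norm g_{\cG}:=\sup_x\,(1+|x|)^3\bigl(|g|+|\nabla g|+|\nabla^2g|\bigr).
\]

\subsection{Organization}

Section~\ref{sec:prelim} contains elementary estimates and the properties of the vortex. The background and the reference solutions are built in Section~\ref{sec:background}. Section~\ref{sec:chain} carries the instability across the scales and proves Theorem~\ref{thm:butterfly}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:gluing}, and the vortex is constructed in Appendix~\ref{app}.

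\section{Preliminaries}\label{sec:prelim}

\subsection{Basic properties}

All data below are even, $\theta_0(-x)=\theta_0(x)$, and this symmetry is preserved by \eqref{eq:SQG}. If $h$ is even, then $u[h](0)=0$, so $|u[h](x)|\le\Lip(h)|x|$. If $h$ is radial, then $u_r[h]=0$ and $e^{\nu t\Delta}h$ solves \eqref{eq:SQG}. The map $h\mapsto u[h]$ is bounded on $L^p$ for $1<p<\infty$.

\begin{lemma}\label{lem:basic}
Let $\theta,\tilde\theta$ solve \eqref{eq:SQG} with the same $\nu>0$ and with data in $L^2\cap L^\infty$. Then
\begin{equation}\label{eq:stab}
\|\theta(t)-\tilde\theta(t)\|_2\le e^{t\|\tilde\theta_0\|_\infty^2/\nu}\|\theta_0-\tilde\theta_0\|_2 .
\end{equation}
For $g\in C_c^\infty$, the function $t\mapsto\ip{\theta(t)}g$ is Lipschitz, uniformly in $0<\nu\le1$.
\end{lemma}

\begin{proof}
The difference $f=\theta-\tilde\theta$ satisfies
\[
\tfrac12\tfrac{\dd}{\dd t}\Norm f_2^2+\nu\Norm{\nabla f}_2^2=\int\tilde\theta\,u[f]\cdot\nabla f\le\|\tilde\theta_0\|_\infty\Norm f_2\Norm{\nabla f}_2 ,
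\]
which gives \eqref{eq:stab}. Moreover $|\frac{\dd}{\dd t}\ip\theta g|\le\Norm{\theta_0}_2^2\Norm{\nabla g}_\infty+\nu\Norm{\theta_0}_2\Norm{\Delta g}_2$.
\end{proof}

The same computation shows that a bounded scalar solving $\partial_tf+u[\theta]\cdot\nabla f=\nu\Delta f$ depends continuously in $C_tL^2$ on its own datum and on $\theta_0$.

\begin{lemma}\label{lem:far}
If $h$ is even and supported in $B_R$, then
\[
|u_r[h](x)|\le C|x|^{-4}\int|x'|^2|h(x')|\dd x'\qquad\text{for }|x|\ge2R .
\]
\end{lemma}

\begin{proof}
Expand the kernel $c(x-x')^\perp/|x-x'|^3$ of $u$ in $x'$. The term of order zero has no radial component. The term of order one integrates to zero because $h$ is even. The remainder is $O(|x'|^2|x|^{-4})$.
\end{proof}

\subsection{The unstable vortex}

The linearization of the inviscid equation at $h$ and its transpose are
\[
\cL_hf=-u[h]\cdot\nabla f-u[f]\cdot\nabla h,\qquad
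\cL_h^Tg=u[h]\cdot\nabla g+\Lambda^{-1}\nabla^\perp\cdot(g\nabla h).
\]
In particular,
\begin{equation}\label{eq:LT}
\Norm{\cL_h^Tg}_2\le\Norm{u[h]\cdot\nabla g}_2+\Norm{g\nabla h}_2 .
\end{equation}

\begin{proposition}\label{prop:vortex}
There are $a\in(0,\frac12)$, a radial $\Theta\in C_c^\infty(B_2)$ that is constant on $B_{2a}$, a number $z\in\mathbb C$ with $\gamma:=\Re z>0$, a function $\phi\in C_c^\infty(B_2\setminus \overline{B_{a}})$ of mode $2$, and a function $\phi^*\in\cG$ of mode $-2$, with the following properties. Write $\cL:=\cL_\Theta$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The angular velocity $\Omega$ of $u[\Theta]$ satisfies $|\Omega(r)|\le C\min\{r^2,r^{-3}\}$. In particular, $\Omega(0)=0$.
\item $\cL\phi=z\phi$, $\ \cL^T\phi^*=z\phi^*$ and $\ip\phi{\phi^*}=1$.
\item If $g\in C_c^\infty$ has an even mode and $g^\flat:=g-\ip\phi g\phi^*-\ip{\bar\phi}g\overline{\phi^*}$, then
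\[
\|e^{t\cL^T}g^\flat\|_{\cG}\le C_g\,e^{\gamma t/2}\qquad\text{for }t\ge0 .
\]
\item The number $Q:=\ip\phi{r^2e^{-2i\varphi}}$ is nonzero. The function $H:=2i\Lambda^{-1}(r^{-1}\Theta'\phi^*)$ belongs to $L^2$, and $H=H_0\,r^2e^{-2i\varphi}+O(r^4)$ on $B_a$ with $H_0\ne0$.
\end{enumerate}
\end{proposition}

Property (iv) says that the mode emits a quadrupole field and responds to a quadrupole placed at its centre. The condition $\Omega(0)=0$ prevents a vortex from detuning the smaller vortices inside it. We fix $\Theta$ from now on, and $C$ denotes constants that depend only on $\Theta$.

\begin{lemma}\label{lem:vortex}
\begin{enumerate}[label=\textup{(\roman*)}]
\item For each $\epsilon>0$ there is a finite set $\mathcal F_\epsilon\subset C_c^\infty$ of functions, each having an even mode, such that all real even $f\in L^2$ satisfy
\[
\Bigl|\int f\,u[f]\cdot\nabla\Theta\Bigr|\le\epsilon\Norm f_2^2+\sum_{g\in\mathcal F_\epsilon}|\ip fg|^2 .
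\]
\item If $h=\ell\,\Theta(\cdot/\ell)$ with $\ell>0$, then $\Norm{\cL_h^Tg}_2\le C\min\{\ell,\ell^{-1}\}^{1/2}\Norm g_\cG$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The Riesz transforms are skew-adjoint, so the integral is the quadratic form of a sum of commutators between Riesz transforms and multiplication by functions in $C_c^\infty$. Such commutators are compact on $L^2$ \cite{Uch}. Since the span of the admissible functions $g$ is dense among even functions, the operator is within $\epsilon$ of its compression to the span of finitely many of them.

(ii) We use \eqref{eq:LT}. If $\ell\le1$, then $\Norm{u[h]}_2+\Norm{\nabla h}_2\le C\ell$. If $\ell\ge1$, then $|u[h](x)|\le C|x|^{3/2}\ell^{-1/2}$ by Proposition~\ref{prop:vortex}(i), and $\nabla h$ is bounded and vanishes on $B_{2a\ell}$.
\end{proof}

\section{Construction of the background}\label{sec:background}

\subsection{Parameters and initial data}

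We shall choose, in this order, large constants $C_0$ and $R\ge4$, a small amplitude $\alpha$, and a small scale ratio $\rho$. Put
\[
\eta:=\alpha^3,\qquad q:=1+\eta,\qquad L:=\log(1/\rho),\qquad \delta:=e^{-L^5},\qquad\kappa:=q\rho^5 .
\]
Constants $C_R$ depend only on $\Theta$ and $R$. The symbol $o(1)$ stands for a quantity that tends to zero as $\rho\to0$ with $C_0,R,\alpha$ fixed, uniformly in everything else. We fix a radial $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$, and set
\[
g_*:=\chi(\cdot/R)\,r^2e^{-2i\varphi},\qquad\text{so that}\qquad\ip\phi{g_*}=Q,\quad\ip{\bar\phi}{g_*}=0 .
\]
The background and the seeds are
\begin{equation}\label{eq:data}
\bar\theta_0(x):=\sum_{k\ge0}(q\rho)^k\Theta(x/\rho^k),\qquad
P_{n,\vartheta}(x):=2\delta\,(q\rho)^n\Re\bigl(e^{i\vartheta}\phi(x/\rho^n)\bigr).
\end{equation}
A term at level $k$ has $H^s$ and $C^{0,s-1}$ norms at most $C(q\rho^{2-s})^k$. We take $\rho$ so small that $q\rho^{2-s}\le\frac12$.

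In this section and the next we fix a finite, possibly empty, family of \emph{old seeds} $P_{n_i,\vartheta_i}$ at distinct levels. We take an integer $n$ larger than all $n_i$ and an angle $\vartheta$, and let $\theta$ solve \eqref{eq:SQG} with
\begin{equation}\label{eq:setting}
\nu=\nu_n:=\rho\,(q\rho^2)^n,\qquad\theta(0)=\bar\theta_0+\sum_iP_{n_i,\vartheta_i}+P_{n,\vartheta}.
\end{equation}
We write $u=u[\theta]$ and $u_r=u_r[\theta]$.

Let $\theta_k$ solve $\partial_t\theta_k+u\cdot\nabla\theta_k=\nu\Delta\theta_k$ with datum equal to the part of $\theta(0)$ at level $k$, including a seed if there is one. Let $\bar\theta_k$ be the heat evolution of the $k$th term of $\bar\theta_0$, and put $\xi_k:=\theta_k-\bar\theta_k$. Then $\theta=\sum_k\theta_k$ and
\begin{equation}\label{eq:xi}
\partial_t\xi_k+u\cdot\nabla\xi_k=\nu\Delta\xi_k-u_r\,\partial_r\bar\theta_k .
\end{equation}
Subscripts such as $\le k$ and $>k$ denote sums over levels.

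\subsection{Coordinates adapted to a level}

A scalar $f(x,t)$ is written in \emph{units of level $k$} as
\[
(q\rho)^{-k}f(\rho^ky,q^{-k}\tau).
\]
In these units \eqref{eq:SQG} keeps its form, with viscosity $\mu_k=\rho(q\rho^2)^{n-k}$, and level $k-l$ is initially $q^{-l}\rho^{-l}\Theta(\rho^ly)$. In passing from the units of level $k+1$ to those of level $k$, times are divided by $q$, $L^2$ norms are multiplied by $q\rho^2$, and second moments are multiplied by $\kappa$.

For $0\le k\le n$ we work on the time interval $0\le\tau\le\bar\tau_k$, and we measure negligible errors by $d_k$, where
\begin{equation}\label{eq:dk}
\bar\tau_k:=L^2+q^{k-n}L^6,\qquad d_k:=e^{-2\gamma\bar\tau_k}.
\end{equation}
On this interval $\mu_k\tau\le2\rho L^6$. The Gaussian factors $\exp(-c/(\rho L^6))$ produced by the heat kernel are therefore much smaller than $d_k$. The initial gradients of distinct levels have disjoint supports, and $L^p$ norms of the transported scalars do not increase. Consequently, in units of level $k$ and for small $\rho$,
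\begin{gather}
\Norm{\nabla\bar\theta_{\le k}}_\infty\le C,\qquad
\Lip\bigl(\bar\theta_{\le k}(\tau)-\bar\theta_{\le k}(0)\bigr)\le C\rho L^6\le\rho^{1/2},\label{eq:bg1}\\
|\nabla\bar\theta_k|+|\nabla\bar\theta_{\le k}|\le d_k\quad\text{on }B_a .\label{eq:bg2}
\end{gather}
At all times and for every $k\ge0$,
\begin{equation}\label{eq:bg3}
\Norm{\xi_k}_{2}+\Norm{\xi_k}_\infty\le C,\qquad
\Norm{\theta_{>k}}_2+\Norm{\xi_{>k}}_2\le C\rho^2,\qquad\Norm{\xi_{>k}}_\infty\le C\rho .
\end{equation}

\subsection{The reference solutions}

Old seeds at outer levels are huge compared with level $k$ in $L^2$, but they are smooth. We absorb them into a reference solution. For $0\le k\le n$, let
\[
\Psi_k=\bar\theta_{\le k}+h_k
\]
be the solution of \eqref{eq:SQG} with viscosity $\nu_n$ whose datum consists of $\bar\theta_{\le k}(0)$ and the old seeds at levels $\le k$.

\begin{lemma}\label{lem:ref}
If $\rho$ is small and $n$ is large depending on the old seeds, then for every $0\le k\le n$, in units of level $k$,
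\[
\Lip(h_k)\le d_k\qquad\text{for }0\le\tau\le\bar\tau_k .
\]
\end{lemma}

\begin{proof}
Write $h=h_k$, $\bar\theta=\bar\theta_{\le k}$ and $v=u[h]$, so that
\[
\partial_\tau h+(u[\bar\theta]+v)\cdot\nabla h+v\cdot\nabla\bar\theta=\mu_k\Delta h .
\]
Define $p\in(\frac32,2)$ by $\rho^{1-2/p}=q^{1/2}$, and set $X:=\Norm{\nabla^2h}_p+\Norm{\nabla^2h}_4$. We have $(2-p)^{-1}\le CL/\eta$. Hence the bound $|\nabla h|\le C|y|^{-1}*|\nabla^2h|$ and its analogue for $v$ give
\[
\Lip(h)\le C\eta^{-1}LX .
\]
For $m\in\{p,4\}$, level $k-l$ contributes at most $Cq^{-l}\rho^{l(1-2/m)}\le Cq^{-l/2}$ to the $L^m$ norms of $\nabla^2\bar\theta$, $\nabla^2u[\bar\theta]$ and $|y|\nabla^3\bar\theta$. It contributes at most $Cq^{-l}$ to $\Lip(\bar\theta)$. All these norms are therefore at most $C/\eta$.

Differentiate the equation twice and estimate in $L^m$. The viscous term has a favourable sign, and $|v|\le\Lip(h)|y|$. We obtain
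\[
X'\le C\bigl(\eta^{-1}+\Lip(h)\bigr)\bigl(X+\Lip(h)\bigr)\le L^2X
\]
as long as $\Lip(h)\le1$. Thus $\Lip(h)\le L^2X(0)e^{L^2\tau}$ as long as the right-hand side is less than $1$. By scaling,
\[
X(0)\le C\delta\sum_{n_i\le k}q^{-(k-n_i)/2}.
\]

Fix $l_*$ with $q^{-l_*}L^6\le1$. If $k\le n-l_*$, then $\bar\tau_k\le L^2+1$ and $X(0)\le C\eta^{-1}e^{-L^5}$, which gives the claim. If $k>n-l_*$, then $\bar\tau_k\le2L^6$, while $X(0)\to0$ as $n\to\infty$. This gives the claim for large $n$.
\end{proof}

From now on $n$ is as large as Lemma~\ref{lem:ref} requires.

\section{Transmission of the instability across scales}\label{sec:chain}

For $0\le k\le n$ put $\zeta_k:=\theta_{\le k}-\Psi_k$. Then $\zeta_k(0)=0$ for $k<n$, and $\zeta_n(0)=P_{n,\vartheta}$. In units of level $k$,
\begin{equation}\label{eq:zeta}
\partial_\tau\zeta_k+u\cdot\nabla\zeta_k+u[\zeta_k]\cdot\nabla\Psi_k=\mu_k\Delta\zeta_k+F_k,\qquad
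F_k:=-u[\theta_{>k}]\cdot\nabla\Psi_k .
\end{equation}
Radial functions do not contribute to $u_r$, so
\begin{equation}\label{eq:ur}
u_r=u_r[h_k]+u_r[\zeta_k]+u_r[\xi_{>k}].
\end{equation}
We follow three quantities, each computed in units of level $k$:
\begin{gather*}
e_k:=\Norm{\zeta_k}_2,\qquad A_k:=\ip{\zeta_k}{\phi^*},\\
N_k:=\int_{|y|<a/2}|y|^2|\xi_{>k}|\dd y+\rho^{-1/2}\Norm{\xi_{>k}}_{L^2(|y|\ge a/2)} .
\end{gather*}
They measure the perturbation of levels $\le k$, the amplitude of the unstable mode of level $k$, and the influence of the deeper levels. Unless stated otherwise, we use units of level $k$ and assume $\tau\le\bar\tau_k$.

\subsection{The equation for the outer levels}

\begin{lemma}\label{lem:F}
We have $\Norm{u_r[\xi_{>k}]}_{L^2(|y|\ge a)}\le CN_k$. Moreover $F_k=F^0+F^1$, where $F^0$ is supported in $B_2$ and
\[
\Norm{F^0}_2\le CN_k,\qquad\Norm{F^1}_2\le C\rho^{1/2}N_k+Cd_k,\qquad\ip{F^0}{\phi^*}=\ip{\xi_{>k}}H .
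\]
\end{lemma}

\begin{proof}
Split $\xi_{>k}$ at $|y|=a/2$. Apply Lemma~\ref{lem:far} to the inner part and $L^2$ boundedness to the outer part. This gives the first claim and also
\begin{equation}\label{eq:urfar}
\Norm{u_r[\xi_{>k}]}_{L^2(|y|\ge a/\rho)}\le C\rho^{1/2}N_k .
\end{equation}
Set $F^0:=-u_r[\xi_{>k}]\Theta'=r^{-1}\Theta'\partial_\varphi\Lambda^{-1}\xi_{>k}$. The identity for $\ip{F^0}{\phi^*}$ follows from $\partial_\varphi\phi^*=-2i\phi^*$. The remainder is
\[
F^1=-u_r[\xi_{>k}]\,(\partial_r\bar\theta_{\le k}-\Theta')-u[\theta_{>k}]\cdot\nabla h_k .
\]
By \eqref{eq:bg1} and \eqref{eq:bg2}, the factor $\partial_r\bar\theta_{\le k}-\Theta'$ is bounded by $d_k$ on $B_a$, by $\rho^{1/2}$ on $B_{a/\rho}$, and by $C$ everywhere. The bound for $F^1$ now follows from \eqref{eq:urfar}, \eqref{eq:bg3} and Lemma~\ref{lem:ref}.
\end{proof}

The dilation $U_lg:=\rho^lg(\rho^l\cdot)$ is unitary on $L^2$. It moves a test function to the scale of level $k-l$.

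\begin{lemma}\label{lem:tested}
For $0\le l\le k$ and $g\in\cG$,
\[
\bigl|\ip{\partial_\tau\zeta_k}{U_lg}-q^{-l}\ip{\zeta_k}{U_l\cL^Tg}-\ip{F_k}{U_lg}\bigr|
\le C\Norm g_\cG\bigl(\rho^{1/2}e_k+\rho^{2l}e_k^2\bigr).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:zeta},
\[
\ip{\partial_\tau\zeta_k-F_k}{U_lg}
=\bigl\langle\zeta_k,\ \cL_{\Psi_k}^TU_lg+\mu_k\Delta U_lg+u[\zeta_k+\theta_{>k}]\cdot\nabla U_lg\bigr\rangle .
\]
Since $\mu_k\le\rho$ and $\Norm{\nabla U_lg}_\infty\le\rho^{2l}\Norm g_\cG$, the last two terms obey the stated bound by \eqref{eq:bg3}.

Write $\Psi_k=\sum_{j\le k}\bar\theta_j(0)+h$. Then $\Lip(h)\le2\rho^{1/2}$ by \eqref{eq:bg1} and Lemma~\ref{lem:ref}. The quantity $\Norm g_2+\Norm{|y|\nabla g}_2$ is invariant under $U_l$, so \eqref{eq:LT} gives $\Norm{\cL_h^TU_lg}_2\le C\rho^{1/2}\Norm g_\cG$. The level $j=k-l$ produces exactly $q^{-l}U_l\cL^Tg$. By Lemma~\ref{lem:vortex}(ii) and scaling, every other level $j\le k$ produces a term of norm at most $C\rho^{|j-k+l|/2}\Norm g_\cG$. Summing over $j$ completes the proof.
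\end{proof}

\subsection{The field of the inner levels}

The next lemma does not require the inner levels to be close to radial. Let $k<n$. We keep the time $\tau$ of level $k$, but measure $\xi_{k+1}$ and $\xi_{>k}$ in the space and amplitude units of level $k+1$, with space variable $w=y/\rho$. In these units put
\[
b:=\Norm{\xi_{k+1}}_2+N_{k+1},\qquad
Z^2:=\int\varrho^7\,\xi_{>k}^2\dd w,\qquad
\varrho(w):=\min\{(|w|-3)_+,\rho^{-1}\}.
\]
By \eqref{eq:bg3}, $b\le C$ at all times. Also $Z(0)=0$.

\begin{lemma}\label{lem:inner}
Let $k<n$. As long as $e_k\le1$,
\begin{gather}
N_k\le C\kappa(b+Z),\label{eq:N}\\
\frac{\dd}{\dd\tau}Z^2\le\frac\gamma2Z^2+C\bigl(b^2+\rho^{-9}e_k^2+d_k^2\bigr).\label{eq:Z}
\end{gather}
If also $q\tau\le\bar\tau_{k+1}$, then, with $\ip{\zeta_{k+1}}{g_*}$ computed in units of level $k+1$,
\begin{equation}\label{eq:signal}
\begin{aligned}
\bigl|\ip{\xi_{>k}}H-\kappa H_0\ip{\zeta_{k+1}}{g_*}\bigr|
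\le{}&C\kappa R^{-1/2}Z+C_R\kappa\bigl(N_{k+1}+\rho^2b+d_{k+1}\bigr)\\
&+C_R\bigl(\rho^{1/2}N_k+\rho^3e_k+d_k\bigr).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Write $\xi=\xi_{>k}=\xi_{k+1}+\xi_{>k+1}$. For $4\le R'\le\rho^{-1}$, the definitions and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:moments}
\int_{|w|\le R'}|w|^2|\xi|\le CR'^3b,\qquad
\int_{R'\le|w|\le1/\rho}|w|^2|\xi|\le CR'^{-1/2}Z,\qquad
\Norm\xi_{L^2(|w|\ge\frac a{2\rho})}\le C\rho^{7/2}Z .
\end{equation}
Take $R'=4$ and convert to the units of level $k$. This proves \eqref{eq:N}.

For \eqref{eq:Z}, sum \eqref{eq:xi} over the levels $>k$ and multiply by $2\varrho^7\xi$. After an integration by parts,
\[
\frac{\dd}{\dd\tau}Z^2\le C\int\varrho^6|\nabla\varrho|\,|u_r|\,\xi^2+C\rho\int\varrho^5\xi^2+C\int\varrho^7|\xi|\,|u_r|\,|\nabla\bar\theta_{>k}| .
\]
The second term is at most $C\rho(Z^2+b^2)$. In the third term, $\bar\theta_{>k}(0)$ is supported in $B_2$ and has diffused for a time at most $C\rho L^6$, while $\varrho$ vanishes on $B_3$. By \eqref{eq:ur}, $u_r$ is the sum of a function of $L^2$ norm at most $C\rho^{-2}$ and a function bounded by $|w|$. The Gaussian bound for the heat kernel therefore bounds this term by $d_kZ$.

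In the first term we treat the three parts of \eqref{eq:ur} separately.
\begin{itemize}
\item Since $|u[h_k]|\le d_k|w|$, this part contributes at most $Cd_k(Z^2+b^2)$.
\item In the present units $\Norm{u[\zeta_k]}_2\le\rho^{-2}e_k$ and $\Norm{\varrho^{5/2}\xi}_\infty\le C\rho^{-5/2}$. This part contributes at most $C\rho^{-9/2}e_kZ$.
\item The function $\xi_{k+1}+\xi_{>k+1}\mathbf 1_{|w|\ge a/2}$ is bounded by $C$ and has $L^2$ norm at most $b$. Its velocity thus has $L^7$ norm at most $Cb^{2/7}$. By Lemma~\ref{lem:far}, the rest of $\xi$ has radial velocity at most $Cb|w|^{-4}$ on $\{|w|\ge3\}$. Hence $\Norm{u_r[\xi]}_{L^7(|w|\ge3)}\le Cb^{2/7}$. By H\"older's inequality this part contributes at most
\[
Cb^{2/7}\Bigl(\int\varrho^7|\xi|^{7/3}\Bigr)^{6/7}\le Cb^{2/7}Z^{12/7}.
\]
\end{itemize}
Young's inequality now gives \eqref{eq:Z}.

For \eqref{eq:signal}, the region $|y|\ge a/2$ contributes at most $C\rho^{1/2}N_k$ to $\ip{\xi_{>k}}H$. On $|y|<a/2$ insert $1=\chi(w/R)+(1-\chi(w/R))$, and use Proposition~\ref{prop:vortex}(iv) and \eqref{eq:moments}. This yields
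\[
\ip{\xi_{>k}}H=\kappa H_0\int g_*\,\xi\dd w+O\bigl(C_R\kappa\rho^2b+\kappa R^{-1/2}Z+\rho^{1/2}N_k\bigr).
\]
Finally,
\[
\xi=\zeta_{k+1}-\zeta_k+h_{k+1}-h_k+\xi_{>k+1}.
\]
Since $g_*$ has mean zero and $|g_*|\le|w|^2$, the last four terms contribute at most $C_R(\rho^{-2}e_k+d_{k+1}+d_k+N_{k+1})$ to $\int g_*\xi\dd w$.
\end{proof}

Below level $n$, viscosity removes the vortices before they can react.

\begin{lemma}\label{lem:killed}
We have $N_n(\tau)\le C\rho^{1/2}\sup_{[0,\tau]}e_n+C\tau d_n$.
\end{lemma}

\begin{proof}
In units of level $n$ the viscosity is $\rho$, and level $n+l$ has size $\rho^l$. Hence
\[
m(\tau):=\Norm{\nabla\bar\theta_{>n}}_\infty\le C\sum_{l\ge1}q^l\bigl(1+\rho^{1-2l}\tau\bigr)^{-3/2},\qquad\int_0^\infty m\dd\tau\le C\rho .
\]
Also $\Norm{|y|\nabla\bar\theta_{>n}}_2\le C\rho^2$ at all times. By \eqref{eq:xi} and \eqref{eq:ur},
\[
\frac{\dd}{\dd\tau}\Norm{\xi_{>n}}_2\le m\bigl(\Norm{\xi_{>n}}_2+e_n\bigr)+C\rho^2d_n,\qquad\xi_{>n}(0)=0 .
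\]
The claim follows from Gronwall's inequality and $N_n\le C\rho^{-1/2}\Norm{\xi_{>n}}_2$.
\end{proof}

\subsection{Bootstrap closure}

Set
\[
\mathfrak c:=\frac{\kappa H_0Q}{\eta z}.
\]
We define starting times $\tau_k'$, predicted amplitudes $Y_k$ and final times $\tau_k$ by downward recursion:
\begin{gather*}
\tau_n':=0,\quad Y_n:=\delta e^{i\vartheta};\qquad\qquad
\tau_k':=\tau_{k+1}/q,\quad Y_k:=\mathfrak c\,A_{k+1}(\tau_{k+1})\quad(k<n);\\
\tau_k:=\tau_k'+\gamma^{-1}\log(\alpha/|Y_k|).
\end{gather*}
The corresponding envelope and predicted mode amplitude are
\[
E_k(\tau):=|Y_k|e^{\gamma(\tau-\tau_k')}=\alpha e^{\gamma(\tau-\tau_k)},\qquad
M_k(\tau):=Y_k\exp\bigl(z(\tau-\tau_k')+\eta z\min\{\tau-\tau_k',0\}\bigr).
\]

\begin{proposition}[Transmission]\label{prop:chain}
One can choose $C_0$ and $R$, then any sufficiently small $\alpha$, and then any sufficiently small $\rho$, so that the following holds. For every $0\le k\le n$ we have $Y_k\ne0$ and $\sqrt L\le\tau_k-\tau_k'\le\tau_k\le\bar\tau_k$, and on $[0,\tau_k]$:
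\begin{enumerate}[label=\textup{(\alph*)}]
\item $e_k\le C_0E_k$ and $N_k\le\alpha E_k$;
\item $|A_k-M_k|\le E_k/20$;
\item $|\ip{\zeta_k}{g_*}-QA_k|\le\sqrt\alpha\,E_k$;
\item $|A_k(\tau)-A_k(\tau_k)e^{z(\tau-\tau_k)}|\le\sqrt\alpha\,E_k(\tau)$ for $\tau\ge\tau_k-\sqrt L$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use downward induction on $k$, and omit the index $k$ from $e,N,A,E,M,Y,F,\zeta,\tau'$.

For $k=n$ we have $\gamma\tau_n=L^5+\log\alpha$. For $k<n$, property (b) at level $k+1$ gives
\begin{equation}\label{eq:amp}
\tfrac{19}{20}\alpha\le|A_{k+1}(\tau_{k+1})|\le\tfrac{21}{20}\alpha ,
\end{equation}
so $4L\le\gamma(\tau_k-\tau')\le6L$. In both cases the bounds on $\tau_k$ follow from \eqref{eq:dk} when $L$ is large. In particular $d_k\le\rho^{10}E$ on $[0,\tau_k]$.

Initially $e(0)\le CE(0)$. By continuity, it suffices to assume
\begin{equation}\label{eq:boot}
e\le C_0E
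\end{equation}
on an interval $[0,\tau^\sharp]\subset[0,\tau_k]$, and to prove (a)--(d) there with $C_0/2$ in place of $C_0$. We require $C_0^2\alpha\le1$, so that $e\le1$.

\medskip
\noindent\emph{Step 1. Size of the forcing.}
If $k=n$, set $S:=0$. If $k<n$, set
\[
S(\tau):=\begin{cases}\alpha e^{q\gamma(\tau-\tau')}=E_{k+1}(q\tau),&\tau\le\tau',\\ e^{\gamma(\tau-\tau')/2},&\tau>\tau'.\end{cases}
\]
Let $k<n$. By \eqref{eq:xi}, \eqref{eq:ur} at level $k+1$, \eqref{eq:bg2} and Lemma~\ref{lem:F},
\[
\frac{\dd}{\dd\tau}\Norm{\xi_{k+1}}_2\le C(e_{k+1}+N_{k+1}+d_{k+1})\le CC_0S\qquad\text{for }\tau\le\tau'.
\]
The initial norm of $\xi_{k+1}$ is zero unless level $k+1$ carries a seed. For the new seed it is at most $C\delta=CS(0)$. For an old seed it is at most $C\delta\le Cd_{k+1}\le CS(0)$, by Lemma~\ref{lem:ref} at time zero. Hence $b\le CC_0S$ on $[0,\tau']$. The same bound holds after $\tau'$, because $b\le C$.

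Both $S^2$ and $E^2$ grow at a rate of at least $\gamma$. Therefore \eqref{eq:Z} and \eqref{eq:N} give
\begin{equation}\label{eq:NZ}
N+\kappa Z\le CC_0\bigl(\kappa S+\rho^{1/2}E\bigr).
\end{equation}
For $k=n$, the same bound for $N$ follows from Lemma~\ref{lem:killed}.

By \eqref{eq:amp}, $\kappa\alpha\le C\eta|Y|$ when $k<n$. Since $\eta/\alpha=\alpha^2$,
\begin{equation}\label{eq:SE}
\frac{\kappa S}E\le\begin{cases}C\eta\,e^{\eta\gamma(\tau-\tau')},&\tau\le\tau',\\ C\alpha^2e^{-\gamma(\tau-\tau')/2},&\tau>\tau'.\end{cases}
\end{equation}
Combining these bounds with Lemma~\ref{lem:F}, we get for small $\alpha$ and $\rho$
\begin{equation}\label{eq:Fsmall}
N+\Norm F_2\le\bigl(CC_0\alpha^2+o(1)\bigr)E\le\alpha E .
\end{equation}
This proves the second half of (a).

\medskip
\noindent\emph{Step 2. The unstable mode.}
Lemma~\ref{lem:tested} with $l=0$ and $g=\phi^*$ gives
\begin{equation}\label{eq:Aode}
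A'=zA+\ip F{\phi^*}+O(\rho^{1/2}e+e^2).
\end{equation}
For $k<n$ let $I:=[\tau'-\sqrt L/2,\tau']$, which lies in $[0,\tau']$. For $k=n$ let $I:=\varnothing$.

On $I$ we use Lemma~\ref{lem:F}, \eqref{eq:signal}, \eqref{eq:NZ}, and properties (a), (c), (d) at level $k+1$. Since $\kappa H_0QA_{k+1}(\tau_{k+1})=\eta zY$, they give
\[
\bigl|\ip F{\phi^*}-\eta zYe^{qz(\tau-\tau')}\bigr|
\le\bigl(CC_0R^{-1/2}+C_R\sqrt\alpha+o(1)\bigr)\kappa S+C_RC_0\rho^{1/2}E .
\]
Outside $I$ we use only $|\ip F{\phi^*}|\le CC_0(\kappa S+\rho^{1/2}E)$. Put
\[
\mathcal R:=\bigl|A'-zA-\eta zYe^{qz(\tau-\tau')}\mathbf 1_I\bigr| .
\]
By \eqref{eq:SE}, the integral of $\kappa S/E$ is $o(1)$ before $I$, at most $C$ over $I$, and at most $C\alpha^2$ after $I$. By \eqref{eq:boot}, $\int e^2/E\le CC_0^2\alpha$. The terms carrying the factor $\rho^{1/2}$ integrate to $o(1)$, because $\tau_k\le2L^6$. Therefore
\begin{equation}\label{eq:Rint}
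\int_0^{\tau^\sharp}\frac{\mathcal R}E\dd\tau\le CC_0R^{-1/2}+C_R\sqrt\alpha+CC_0^2\alpha+o(1)\le\frac1{40},
\end{equation}
if we choose $R$ large, then $\alpha$ small, and then $\rho$ small.

For $k=n$ we have $A(0)=Y$, and $A(0)e^{z\tau}=M(\tau)$. For $k<n$ we have $A(0)=0$, and the resonant term gives
\[
\int_{I\cap[0,\tau]}e^{z(\tau-\sigma)}\,\eta zYe^{qz(\sigma-\tau')}\dd\sigma
=M(\tau)+O\bigl(e^{-\eta\gamma\sqrt L/2}E(\tau)\bigr).
\]
In both cases Duhamel's formula and \eqref{eq:Rint} prove (b). In particular $|A|\le2E$.

Over times later than $\tau'$, the integral of $\mathcal R/E$ is at most $CC_0^2\alpha+o(1)\le\sqrt\alpha$. Once $\tau^\sharp=\tau_k$, integrating backwards from $\tau_k$ gives (d).

\medskip
\noindent\emph{Step 3. The other components.}
Let $g\in C_c^\infty$ have an even mode. Apply Lemma~\ref{lem:tested} with $l=0$ at time $\sigma$ to the test function $e^{(\tau-\sigma)\cL^T}g^\flat$, and integrate in $\sigma$. The initial term vanishes, since $\zeta(0)$ is a linear combination of $\phi$ and $\bar\phi$. By Proposition~\ref{prop:vortex}(iii) and \eqref{eq:Fsmall},
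\begin{equation}\label{eq:flat}
|\ip{\zeta(\tau)}{g^\flat}|\le C_g\int_0^\tau e^{\gamma(\tau-\sigma)/2}\bigl(\Norm F_2+\rho^{1/2}e+e^2\bigr)\dd\sigma
\le C_g\bigl(C_0^2\alpha+o(1)\bigr)E(\tau).
\end{equation}
The choice $g=g_*$ proves (c) for small $\alpha$. Since $|A|\le2E$ and $C_0^2\alpha\le1$, we also obtain
\begin{equation}\label{eq:weak0}
|\ip\zeta g|\le C_gE ,
\end{equation}
with $C_g$ depending only on $g$ and $\Theta$.

Next let $1\le l\le k$, and test with $U_l\,e^{q^{-l}(\tau-\sigma)\cL^T}g$. The $\cG$ norm of $e^{q^{-l}(\tau-\sigma)\cL^T}g$ is at most $C_ge^{\gamma(\tau-\sigma)}$. The operator $U_l$ multiplies $L^\infty$ norms by $\rho^l$. So the pairings with $F^0$ and $\zeta(0)$, which are supported in $B_2$, gain a factor $\rho$. The term $F^1$ and the errors in Lemma~\ref{lem:tested} are at most $CC_0\rho^{1/2}E$. Hence
\begin{equation}\label{eq:weakl}
|\ip\zeta{U_lg}|\le C_gC_0\,\rho^{1/2}L^6E\qquad\text{uniformly in }1\le l\le k .
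\end{equation}

\medskip
\noindent\emph{Step 4. The $L^2$ norm.}
By \eqref{eq:zeta}, \eqref{eq:bg1} and Lemma~\ref{lem:ref},
\[
\frac12\frac{\dd}{\dd\tau}e^2\le\sum_{l=0}^kq^{-l}\Bigl|\int\zeta\,u[\zeta]\cdot(\nabla\Theta)(\rho^ly)\dd y\Bigr|+C\rho^{1/2}e^2+\Norm F_2\,e .
\]
Apply Lemma~\ref{lem:vortex}(i) with $\epsilon=\gamma/8$ for $l=0$. For $l\ge1$ apply its dilated form with $\epsilon=\gamma\eta/8$, and note that $\sum_{l\ge1}q^{-l}=\eta^{-1}$. By \eqref{eq:weak0} and \eqref{eq:weakl}, the sum over $l$ is at most
\[
\tfrac\gamma4e^2+CE^2+o(1)E^2 .
\]
Together with \eqref{eq:Fsmall}, this gives $\frac{\dd}{\dd\tau}e^2\le\gamma e^2+CE^2$. Hence $e\le C_1E$, where $C_1$ depends only on $\Theta$. We take $C_0:=2C_1$. This choice is independent of $R$, $\alpha$ and $\rho$, and it closes the bootstrap.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:butterfly}}

We now fix all the parameters, and record what happens at a prescribed time.

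\begin{corollary}\label{cor:winding}
There are $\hat\tau,c_*>0$ with the following property. Fix the old seeds and $k\ge0$, and let $n$ be sufficiently large. Then for every $\tau\in(\hat\tau/q,\hat\tau]$ the closed curve
\[
\vartheta\longmapsto\ip{\theta(\tau)}{g_*}\qquad\text{(in units of level $k$)}
\]
stays outside the disc of radius $c_*$ and has winding number one about the origin.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:basic} and the comment after it, all the functions $\tau_j'$, $\tau_j$, $Y_j$ and $A_j$ are continuous in $\vartheta$. The curve $Y_n$ has winding number one. By Proposition~\ref{prop:chain}(b), $A_j(\tau_j)$ is homotopic in $\mathbb C\setminus\{0\}$ to $Y_je^{z(\tau_j-\tau_j')}$. The exponent is a continuous periodic function of $\vartheta$, so this curve is homotopic to $Y_j$. By induction, every $Y_j$ has winding number one.

By \eqref{eq:amp}, $|\gamma(\tau_j-\tau_j')+\log|\mathfrak c||\le0.06$ for $j<n$. Put $\tau_*:=-q\log|\mathfrak c|/(\gamma\eta)$. Summing the recursion $\tau_j=\tau_{j+1}/q+(\tau_j-\tau_j')$, we find for large $n$
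\[
|\tau_j-\tau_*|\le\frac1{10\gamma\eta}\qquad\text{for }j\in\{k,k+1\}.
\]
Set $\hat\tau:=\tau_*-1/(10\gamma\eta)$, which is positive. If $\hat\tau/q<\tau\le\hat\tau$, then
\[
\tau_k'-\frac1{5\gamma\eta}\le\tau\le\tau_k,\qquad\text{and so}\qquad|M_k(\tau)|\ge e^{-1/5}E_k(\tau).
\]
Radial functions pair to zero with $g_*$. Hence $\ip\theta{g_*}=\ip{\zeta_k+h_k+\xi_{>k}}{g_*}$, and Proposition~\ref{prop:chain} gives
\[
|\ip\theta{g_*}-QM_k|\le\Bigl(\frac{|Q|}{20}+\sqrt\alpha+C_R\alpha+o(1)\Bigr)E_k\le\frac{|Q|}{10}E_k ,
\]
provided $\alpha$ and $\rho$ were chosen small enough. So the curve is homotopic to $QM_k(\tau)$, hence to $Y_k$. Its modulus is at least $\frac12|Q|E_k(\tau)\ge c_*:=\frac12|Q|\alpha e^{-\gamma\tau_*-1/\eta}$.
\end{proof}

Return to the original variables. For $t\in(0,\hat\tau]$, let $k(t)\ge0$ be the integer with $q^{k(t)}t\in(\hat\tau/q,\hat\tau]$. Put
\[
g_t(x):=(q\rho^3)^{-k(t)}g_*\bigl(x/\rho^{k(t)}\bigr).
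\]
Then $\ip{\theta(t)}{g_t}$ is exactly the quantity in Corollary~\ref{cor:winding}.

\begin{proof}[Proof of Theorem~\ref{thm:butterfly}]
Take no old seeds, and let $P_n:=P_{n,0}$, so that $\Norm{P_n}_{H^s}\le C2^{-n}$. For each $t\in(0,\hat\tau]$ and all large $n$, we have $|\ip{\theta^n(t)}{g_t}|\ge c_*$, whereas $\ip{\bar\theta_0}{g_t}=0$. This proves the claim on $(0,\hat\tau]$.

If $\theta$ solves \eqref{eq:SQG} with viscosity $\nu$, then $\beta\theta(x,\beta t)$ solves it with viscosity $\beta\nu$. Taking $\beta$ small makes the datum smaller than $\eps$ and makes $\hat\tau/\beta\ge T$.
\end{proof}

\section{Gluing of the seeds and failure of the inviscid limit}\label{sec:gluing}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the rescaling just used, it suffices to construct the datum for $T=\hat\tau$, with finite norms. Let $(t_j,\omega_j)_{j\ge1}$ be a sequence in which every pair of rational numbers in $(0,\hat\tau]\times\R$ appears infinitely often.

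\medskip
\noindent\emph{Step 1. Choice of the seeds.}
Suppose that $(n_i,\vartheta_i)$ have been chosen for $i<j$, and regard them as the old seeds. Take $n_j>n_{j-1}$ so large that Corollary~\ref{cor:winding} applies with $n=n_j$ and $k=k(t_j)$. A curve of winding number one meets every ray from the origin. We can therefore choose $\vartheta_j$ so that the solution $\theta^{(j)}$ with viscosity $\nu_{n_j}$ and datum $\bar\theta_0+\sum_{i\le j}P_{n_i,\vartheta_i}$ satisfies
\begin{equation}\label{eq:target}
\ip{\theta^{(j)}(t_j)}{g_{t_j}}\in e^{i\omega_j}[c_*,\infty).
\end{equation}
Whatever the later choices are, the seeds with index $i>j$ have total $L^2$ norm at most $C(q\rho^2)^{n_{j+1}}$. By \eqref{eq:stab} at the fixed viscosity $\nu_{n_j}$, we may require $n_{j+1}$ to be so large that adding these seeds changes the left-hand side of \eqref{eq:target} by at most $1/j$.

Define
\[
\theta_0:=\bar\theta_0+\sum_{j\ge1}P_{n_j,\vartheta_j}.
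\]
The series converges in $H^s\cap C^{0,s-1}$ and is supported in $B_2$. Only finitely many of its terms are nonzero near any point $x\ne0$, so $\theta_0$ is smooth away from the origin. Its viscous solutions satisfy
\begin{equation}\label{eq:final}
\operatorname{dist}\Bigl(\ip{\theta^{\nu_{n_j}}(t_j)}{g_{t_j}},\ e^{i\omega_j}[c_*,\infty)\Bigr)\le\frac1j .
\end{equation}

\medskip
\noindent\emph{Step 2. Arbitrary times and phases.}
Fix $t\in(0,\hat\tau]$ and $\omega\in\R$. Choose indices $j\to\infty$ along which $t_j\le t$, $t_j\to t$ and $\omega_j\to\omega$. The function $k(\cdot)$ is constant on a left neighbourhood of $t$, so $g_{t_j}=g_t$ for large $j$. By Lemma~\ref{lem:basic},
\[
\ip{\theta^{\nu_{n_j}}(t)}{g_t}-\ip{\theta^{\nu_{n_j}}(t_j)}{g_t}\longrightarrow0 .
\]
These numbers are bounded. By \eqref{eq:final}, a subsequence of $\ip{\theta^{\nu_{n_j}}(t)}{g_t}$ converges to a point of $e^{i\omega}[c_*,\infty)$. This is the first assertion of the theorem.

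Along a further subsequence, $\theta^{\nu_{n_j}}$ converges in $C([0,\hat\tau];L^2_{\rm weak})$ to a vanishing viscosity solution. Distinct values of $\omega\in[0,2\pi)$ give solutions that differ at time $t$. Hence there is a continuum of them.
\end{proof}

\appendix

\section{Construction of the unstable vortex}\label{app}

We prove Proposition~\ref{prop:vortex}. The vortex is a sum of three concentric discs with smoothed edges. The edge waves of the two outer discs resonate, and the innermost disc cancels the rotation at the centre.

\medskip
\noindent\emph{Step 1. Angular modes.}
On functions of mode $\pm m$, the operator $\Lambda^{-1}$ acts on the radial profile by
\[
G_mf(r)=\int_0^\infty G_m(r,r')f(r')\,r'\dd r',\qquad
G_m(r,r')=\frac1{2\pi}\int_0^{2\pi}\frac{\cos m\beta}{|r-r'e^{i\beta}|}\dd\beta .
\]
Let $\ell=r/r'\le\frac12$. Multiplying the binomial series of $(1-\ell e^{\pm i\beta})^{-1/2}$, as in \cite[Appendix~A]{CMX}, gives
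\begin{equation}\label{eq:G}
0\le G_m\le\frac{2\ell^m}{r'},\qquad
G_1=\frac{\ell}{2r'}\bigl(1+O(\ell^2)\bigr),\qquad
G_2=\frac{3\ell^2}{8r'}\bigl(1+O(\ell^2)\bigr).
\end{equation}
By dominated convergence, the kernel $G_2-G_1$ is continuous across the diagonal. Since $\cos2\beta-\cos\beta=-2\sin\frac{3\beta}2\sin\frac\beta2$,
\[
c_0:=(G_2-G_1)(1,1)=-\frac1{2\pi}\int_0^{2\pi}\sin\frac{3\beta}2\dd\beta=-\frac2{3\pi}.
\]
For a radial $\Theta$ put $p:=\Theta'/r$. Then $r\Omega=G_1(rp)$, and
\begin{equation}\label{eq:Lmode}
\cL(fe^{im\varphi})=-im\bigl(\Omega f-p\,G_{|m|}f\bigr)e^{im\varphi},\qquad
\cL^T(ge^{im\varphi})=im\bigl(\Omega g-G_{|m|}(pg)\bigr)e^{im\varphi}.
\end{equation}

\medskip
\noindent\emph{Step 2. The profile.}
For $0<h<1$, let $D$ be smooth, with $D=1$ on $[0,1]$, $D'<0$ on $(1,1+h)$, and $D=0$ on $[1+h,\infty)$. For small $\sigma>0$ set
\[
\Theta(r):=\sum_{j=1}^3b_jR_jD(r/R_j),\qquad R_j:=\sigma^{j-1},\qquad(b_1,b_2,b_3):=(1,-b,b-1),
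\]
where $b$ is close to $\frac{3\pi}4-1\approx1.356$ and will be fixed below. Put $a:=\sigma^2/2$. The $j$th disc contributes $b_j$ times a common constant to $\Omega(0)$, and $\sum_jb_j=0$. Since $\Omega(|x|)$ is smooth and $u[\Theta]=O(|x|^{-2})$, property (i) follows.

Let $I_j:=(R_j,(1+h)R_j)$ and $\mathcal X:=L^2(I_1\cup I_2\cup I_3,\ |p|\,r\dd r)$. Let $B_m$ be the operator $g\mapsto\Omega g-G_m(pg)$ on $\mathcal X$. For $m\ge2$, the same formula defines a bounded operator $\widetilde B_m$ on $L^2(r\dd r)$. For nonreal $c$ in the resolvent set of $B_m$,
\[
(\widetilde B_m-c)^{-1}f=(\Omega-c)^{-1}\Bigl(f+G_m\bigl(p\,(B_m-c)^{-1}f\bigr)\Bigr).
\]
So the nonreal spectrum of $\widetilde B_m$ is contained in that of $B_m$, and a simple nonreal eigenvalue of $B_m$ is a simple eigenvalue of $\widetilde B_m$.

The function $p$ has a fixed sign on each $I_j$. Hence the diagonal blocks of $B_m$ are self-adjoint. The measure of $I_j$ is $|b_j|R_j$, so by \eqref{eq:G} the off-diagonal blocks have norm at most $C(2\sigma)^m\sigma^{1/2}$, with an absolute constant $C$. Therefore, uniformly in $h$,
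\begin{equation}\label{eq:highm}
m\,|\Im c|\le C\sigma^{9/2}\qquad\text{for }c\in\operatorname{spec}B_m,\quad m\ge4 .
\end{equation}

\medskip
\noindent\emph{Step 3. Reduction to a matrix.}
Let $\Omega_j$ be the angular velocity of the $j$th disc. On $I_j$, the operator $T_jg:=\Omega_jg-G_1(pg)$ is self-adjoint and annihilates the function $r$. So $T:=\bigoplus_jT_j$ commutes with the orthogonal projection $\Pi$ onto the span of the three functions $r\mathbf 1_{I_j}$, and $T\Pi=0$.

The difference $B_2-T$ consists of multiplication by $\sum_{i\ne j}\Omega_i$ on $I_j$, and of integral operators with kernels $G_1-G_2$ on the diagonal blocks and $-G_2$ on the others. As $h\to0$ with $\sigma$ fixed, these multipliers and kernels become uniformly close to constants on each block. Thus, up to an error whose norm tends to zero, $B_2$ is the direct sum of a self-adjoint operator on $\ker\Pi$ and a $3\times3$ matrix $\mathsf M$ on the range of $\Pi$. In the coordinates $g|_{I_j}\approx R_j^2\mathsf y_j$,
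\[
\mathsf M_{ii}=b_ic_0-\sum_{j\ne i}b_j\frac{R_j^2}{R_i}G_1(R_i,R_j),\qquad
\mathsf M_{ij}=b_j\frac{R_j^3}{R_i^2}G_2(R_i,R_j)\quad(i\ne j).
\]
By \eqref{eq:G},
\begin{gather*}
\mathsf M_{11}=c_0+O(\sigma^2),\quad
\mathsf M_{22}=-\tfrac12-bc_0+O(\sigma^2),\quad
\mathsf M_{33}=(b-1)(\tfrac12+c_0)+O(\sigma^2),\\
\mathsf M_{ij}=\tfrac38b_j\bigl(1+O(\sigma^2)\bigr)\quad(j<i),\qquad
\mathsf M_{ij}=\tfrac38b_j\sigma^{5(j-i)}\bigl(1+O(\sigma^2)\bigr)\quad(j>i).
\end{gather*}
The equation $\mathsf M_{11}=\mathsf M_{22}$ is affine in $b$, and we fix $b=\frac{3\pi}4-1+O(\sigma^2)$ by solving it. Then $\mathsf M_{33}>0>c_0$.

Eliminate $\mathsf y_3$ from the eigenvalue equation. For $c$ near $c_0$ it becomes
\[
\bigl(c-\mathsf M_{11}+O(\sigma^5)\bigr)\bigl(c-\mathsf M_{11}+O(\sigma^5)\bigr)=-\tfrac9{64}b\,\sigma^5\bigl(1+O(\sigma^2)\bigr).
\]
By Rouch\'e's theorem, $\mathsf M$ has two simple eigenvalues $c$ and $\bar c$, with
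\[
c=\mathsf M_{11}+\tfrac38i\sqrt b\,\sigma^{5/2}\bigl(1+O(\sigma)\bigr).
\]
Its third eigenvalue is real. Normalize the eigenvector for $c$ by $\mathsf y_2=1$. Then
\[
|\mathsf y_1|=\sqrt b\,\sigma^{5/2}\bigl(1+O(\sigma)\bigr),\qquad
\mathsf y_3=-\frac{3b}{8(c_0-\mathsf M_{33})}+O(\sigma).
\]
For small $\sigma$ this gives
\begin{equation}\label{eq:nondeg}
\sum_jb_jR_j^5\mathsf y_j=\mathsf y_1+O(\sigma^5)\ne0,\qquad
\sum_jb_j\mathsf y_j=-b\Bigl(1+\frac{3(b-1)}{8(c_0-\mathsf M_{33})}\Bigr)+O(\sigma)\ne0 .
\end{equation}
For the second statement we used $\frac38(b-1)<0.14$ and $|c_0-\mathsf M_{33}|>0.21$.

\medskip
\noindent\emph{Step 4. The eigenfunctions.}
Fix $\sigma$ so small that \eqref{eq:nondeg} holds and the right-hand side of \eqref{eq:highm} is less than $\frac14\Im c$. Then take $h$ small. By the perturbation theory of isolated eigenvalues, $B_2$ has a simple eigenvalue near $c$, which we again call $c$. Its eigenvector $g_c$ converges to the one above as $h\to0$. Apart from $c$ and $\bar c$, the spectrum of $B_2$ is as close to the real axis as we wish.

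Put $z:=-2ic$, so that $\gamma=2\Im c$. Extend $g_c$ to $(0,\infty)$ by the formula $g_c=G_2(pg_c)/(\Omega-c)$. Iterating this formula shows that $g_ce^{-2i\varphi}$ is smooth, lies in every $H^j$, and belongs to $\cG$. Define
\[
\phi:=p\,g_c\,e^{2i\varphi},\qquad\phi^*:=\lambda\,g_c\,e^{-2i\varphi}.
\]
By \eqref{eq:Lmode}, these are eigenfunctions of $\cL$ and $\cL^T$ with eigenvalue $z$. The eigenvalue is simple, so we can choose $\lambda\ne0$ with $\ip\phi{\phi^*}=1$. This proves (ii).

By \eqref{eq:G}, $H$ has the expansion stated in (iv). The numbers $Q$ and $H_0$ are nonzero multiples of $\int pg_c\,r^3\dd r$ and $\int pg_c\,r^{-2}\dd r$. As $h\to0$, these integrals converge to minus the two sums in \eqref{eq:nondeg}. This proves (iv) for small $h$.

\medskip
\noindent\emph{Step 5. The semigroup.}
On radial functions $\cL^T=0$. On any other fixed even mode $m$, the operator $\cL^T$ is bounded on $L^2$. By Steps 2 and 4, its spectrum lies in $\{\Re\le\gamma/4\}$, except for the simple eigenvalues $z$ (when $m=-2$) and $\bar z$ (when $m=2$). The map $g\mapsto g^\flat$ removes the corresponding spectral projections. Hence $g(t):=e^{t\cL^T}g^\flat$ satisfies $\Norm{g(t)}_2\le C_ge^{\gamma t/3}$.

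By \eqref{eq:Lmode},
\[
g(t)=e^{im\Omega t}g^\flat-im\int_0^te^{im\Omega(t-t')}\Lambda^{-1}\bigl(p\,g(t')\bigr)\dd t' .
\]
The norm of multiplication by $e^{im\Omega t}$ on $H^j$ and on $\cG$ grows at most polynomially in $t$. On mode $m$ with $|m|\ge2$, the map $g\mapsto\Lambda^{-1}(pg)$ sends $H^j$ to $H^{j+1}$. It also sends $H^3$ to $\cG$, because $pg$ has compact support and its moments of order zero and one vanish. Applying the formula four times, we obtain the bound $C_ge^{\gamma t/3}$ successively in $H^1$, $H^2$, $H^3$ and $\cG$. This proves (iii) and completes the proof of Proposition~\ref{prop:vortex}. \qed

\end{document}
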